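# The Johnson kernel has a quintic generating set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Johnson kernel of a genus $g$ surface is generated by the Johnson kernels of $\binom g5$ explicit subsurfaces of genus $5$. It follows that its minimal number of generators grows exactly like $g^5$. The main step is a pair of generation theorems for the lower central series of a surface group.

## 1. Introduction

For $n\le 1$, write $\mathrm{Mod}_{g,n}$ for the mapping class group of a compact oriented surface $\Sigma_{g,n}$ of genus $g$ with $n$ boundary components. Put $\pi=\pi_1(\Sigma_{g,1})$, based on the boundary, and let $\gamma_k\pi$ be the $k$th term of its lower central series. The kernel of the action of $\mathrm{Mod}_{g,1}$ on $\pi/\gamma_2\pi$ is the *Torelli group* $\mathcal I_{g,1}$. The kernel of the action on $\pi/\gamma_3\pi$ is the *Johnson kernel* $\mathcal K_{g,1}$. Their images in $\mathrm{Mod}_{g,0}$ are $\mathcal I_{g,0}$ and $\mathcal K_{g,0}$.

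The group $\mathcal K_{g,1}$ is also the kernel of the Johnson homomorphism $\tau\colon \mathcal I_{g,1}\to\wedge^3H_1(\Sigma_{g,1};\mathbb Z)$ [11]. For $g\ge3$, Johnson [13] proved that $\mathcal K_{g,n}$ is generated by *separating twists*, that is, Dehn twists about separating curves.

**Finite generation of the Johnson kernel.** Whether finitely many twists suffice was open for three decades. Dimca and Papadima [6] showed that $H_1(\mathcal K_{g,0};\mathbb Q)$ is finite-dimensional for $g\geq 4$. Ershov and He [8] then proved that $\mathcal K_{g,n}$ is finitely generated for $g\ge12$. Church, Ershov and Putman [3] extended this to $g\ge4$.

**How many generators?** Those proofs use Bieri–Neumann–Strebel invariants and do not exhibit generators. Ershov and Franz [7] made them effective. Their generators are indexed by a box in a lattice whose rank is cubic in $g$, so their number is exponential in $g^3$. We know of no earlier polynomial bound.

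The known lower bound is far smaller. Building on Dimca–Hain–Papadima [5], Morita, Sakasai and Suzuki [14] proved that for $g\ge6$,
$$H_1(\mathcal K_{g,0};\mathbb Q)\cong \mathbb Q\oplus V_{2,2}\oplus V_{3,1,1},\tag{1}$$
where $V_\lambda$ is the irreducible representation of $\mathrm{Sp}_{2g}$ indexed by $\lambda$. This space has dimension of order $g^5$.

For the Torelli group, Putman [17] closed the corresponding gap. He replaced Johnson's exponential generating set [12] with a cubic one.

**Main theorem.** We close the gap for the Johnson kernel.

**Theorem A.** *There is a constant $C$ such that for $g\ge5$ and $n\le1$, the group $\mathcal K_{g,n}$ is generated by at most $C\binom g5$ separating twists. For $g\ge6$, every generating set has at least $192\binom g5$ elements.*

The generators live on the following subsurfaces. Let $\Delta$ be a disc with $g$ small holes arranged from left to right along its horizontal diameter. Form $\Sigma_{g,1}$ by gluing a one-holed torus $D_i$, called a *handle*, into the $i$th hole. Put the basepoint $*$ at the bottom of the disc and join it to $D_i$ by a straight arc $\eta_i$.

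For $I\subset\{1,\dots,g\}$, let $\Sigma_I\cong\Sigma_{|I|,1}$ be a regular neighborhood of $\bigcup_{i\in I}(D_i\cup\eta_i)$. Let $\mathcal K_I\cong\mathcal K_{|I|,1}$ be the group of elements of $\mathcal K_{g,1}$ supported on $\Sigma_I$.

**Theorem B.** *For $g\ge5$, the group $\mathcal K_{g,1}$ is generated by the subgroups $\mathcal K_I$ with $|I|=5$.*

Theorem A follows. By [3] and [13], some finite number $C$ of separating twists generates $\mathcal K_{5,1}$. Theorem B then gives the upper bound for $\mathcal K_{g,1}$, and so also for its quotient $\mathcal K_{g,0}$.

For the lower bound, consider the $32\binom g5$ weights $\pm e_{i_1}\pm\dots\pm e_{i_5}$ with distinct indices. Each occurs in $V_{3,1,1}$ with multiplicity $6$, the number of standard tableaux of shape $(3,1,1)$. Now apply (1).

*Remark.* The number $5$ in Theorem B cannot be lowered. The group $\mathcal K_{4,1}$ is finitely generated, so the same statement with $|I|=4$ would give $O(g^4)$ generators.

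**The abelianization.** The group $H_1(\mathcal K_{g,1};\mathbb Z)$ has torsion [15], which (1) does not see. Theorem B controls it uniformly in the genus.

**Corollary C.** *There is a positive integer that annihilates the torsion subgroup of $H_1(\mathcal K_{g,1};\mathbb Z)$ for all $g\ge5$. For every field $\mathbb F$, the dimension of $H_1(\mathcal K_{g,1};\mathbb F)$ agrees for large $g$ with a polynomial in $g$ of degree $5$.*

**Outline of the proof.** As in Johnson's paper [12], we show that the proposed generators generate a normal subgroup of $\mathrm{Mod}_{g,1}$. Conjugating $\mathcal K_I$ by a standard Dehn twist brings in at most one new handle. The new elements push a curve in that handle along loops in $\gamma_3\pi_1(\Sigma_I)$. We must therefore generate $\gamma_3\pi_1(\Sigma_{5,1})$ by orbits of loops that miss a handle. This is done in §4, using a similar statement about $\gamma_2\pi_1(\Sigma_{4,1})$ from §3.

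Both statements are modelled on a lemma of Putman [17, §4] about Torelli orbits in $\gamma_2\pi$. His proof uses elements of $\mathcal I_{g,1}$ that conjugate part of $\pi$ by a homologically nontrivial loop. These do not lie in $\mathcal K_{g,1}$, so a different argument is needed.

The subsurfaces $\Sigma_I$ appear in work of Church and Putman [4]. They proved that each term of the Johnson filtration is generated by elements supported on subsurfaces of bounded genus. Their theorem uses infinitely many subsurfaces, so it does not bound the number of generators.

**Deeper terms.** We do not treat the kernel of the action on $\pi/\gamma_{k+1}\pi$ for $k\geq 3$. The coset argument in §3 depends on $\pi/\gamma_2\pi$ being abelian. Putman's theorem and Theorem A answer the cases $k=1$ and $k=2$ of the following question.

**Question 1.1.** *For fixed $k$, does the minimal number of generators of this kernel grow like $g^{2k+1}$?*

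## 2. The Johnson kernel on subsurfaces

In §2.1 we compare the $\Sigma_I$ with other subsurfaces containing the same handles. In §2.2 and §2.3 we study two kinds of disc-pushing maps.

Our commutator convention is $[x,y]=xyx^{-1}y^{-1}$. Put $A_i=\pi_1(D_i\cup\eta_i,*)$, so that $\pi=A_1*\dots*A_g$. The group $\pi_I=\pi_1(\Sigma_I,*)$ is generated by the $A_i$ with $i\in I$. It is a retract of $\pi$, so $\gamma_k\pi\cap\pi_I=\gamma_k\pi_I$. We write $\pi_{123}$ for $\pi_{\{1,2,3\}}$, and so on.

Let $c_i\in\gamma_2A_i$ be the loop around $\partial D_i$, oriented so that $c_1\cdots c_g$ is the boundary loop. Let $\mathrm{Mod}_I$ be the group of mapping classes supported on $\Sigma_I$. We will use the following facts freely.

- If $I\subset J$, then $\mathrm{Mod}_I\subset\mathrm{Mod}_J$.
- The group $\mathrm{Mod}_I$ preserves $\pi_I$ and fixes the ordered product $\prod_{i\in I}c_i$.
- If $I$ consists of consecutive integers and $j\notin I$, then $\mathrm{Mod}_I$ fixes $A_j$ pointwise.
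- For any subsurface $S\cong\Sigma_{h,1}$, the elements of $\mathcal K_{g,1}$ supported on $S$ form the Johnson kernel $\mathcal K(S)$ of $S$. This follows from the naturality of $\tau$.

### 2.1. Standard subsurfaces

Call a subsurface $S\cong\Sigma_{h,1}$ *standard* if its boundary lies in $\Delta$. Its *index set* is $\{i : D_i\subset S\}$. Call $S$ *based* if it meets $\partial\Sigma_{g,1}$ in an interval around $*$. Let $\mathcal B$ be the group of mapping classes supported on $\Delta$.

**Lemma 2.1.** *The group $\mathcal B$ lies in the subgroup generated by the $\mathcal K_I$ with $|I|\le2$. If $S$ is standard with index set $I$, then $\mathcal K(S)=b\mathcal K_Ib^{-1}$ for some $b\in\mathcal B$. If $S$ is based, we can also arrange that $\pi_1(S,*)=b(\pi_I)$.*

*Proof.* By the usual generators for the framed pure braid group, $\mathcal B$ is generated by the twists about the separating curves $\partial D_i$ and $\partial\Sigma_{\{i,j\}}$. By the classification of surfaces, two simple closed curves in $\Delta$ that enclose the same holes differ by an element of $\mathcal B$. The same holds for two arcs that have the same endpoints on the outer boundary and cut off the same holes. ∎

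**Lemma 2.2.** *Let $\mathcal F$ be a family of index sets that includes all sets of size at most $3$, and let $\mathcal M$ be generated by the $\mathcal K_I$ with $I\in\mathcal F$. Fix an index $j$. Let $L$ be an $\mathcal M$-invariant subgroup of $\pi$ that contains $\gamma_3\pi_I$ whenever $j\in I\in\mathcal F$. Then $f(z)z^{-1}\in L$ for all $f\in\mathcal M$ and $z\in A_j$.*

*Proof.* We have
$$(ff')(z)z^{-1}=f\big(f'(z)z^{-1}\big)\cdot f(z)z^{-1}.$$
The elements $f\in\mathcal M$ with $f(z)z^{-1}\in L$ therefore form a subgroup $\mathcal M_z$.

If $j\in I\in\mathcal F$ and $f\in\mathcal K_I$, then $f(z)z^{-1}\in\gamma_3\pi_I$. Hence $\mathcal K_I\subset\mathcal M_z$. Applying this to sets of size at most $3$ shows that $\mathcal B\subset\mathcal M_z$.

If $j\notin I\in\mathcal F$, choose a standard subsurface $S$ with index set $I$ that misses $D_j\cup\eta_j$. The group $\mathcal K(S)$ fixes $z$, and $\mathcal K_I$ is a $\mathcal B$-conjugate of it. So again $\mathcal K_I\subset\mathcal M_z$. ∎

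### 2.2. Pushing a nonseparating curve

Let $S\cong\Sigma_{h,1}$ have a basepoint on its boundary. Join $S$ to an annulus by a band attached at the basepoint. Call the result $Y\cong\Sigma_{h,2}$, and let $\alpha$ be the boundary component of the annulus that the band does not touch.

Capping $\alpha$ with a disc gives a split Birman exact sequence (see [9, §4.2]), so
$$\mathrm{Mod}(Y)=\mathcal P\rtimes\mathrm{Mod}(S).$$
The *disc-pushing group* $\mathcal P$ is the fundamental group of the unit tangent bundle of $S$. There is a $\mathrm{Mod}(S)$-equivariant central extension
$$1\longrightarrow\langle T_\alpha\rangle\longrightarrow\mathcal P\longrightarrow\pi_1(S)\longrightarrow1 .$$
Since $\pi_1(S)$ is free, $\gamma_k\mathcal P$ maps isomorphically onto $\gamma_k\pi_1(S)$ for $k\ge2$. If $S'\subset S$ is a based subsurface, then the preimage of $\pi_1(S')$ is supported on the union of $S'$, the band and the annulus.

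**Lemma 2.3.** *Suppose that $Y$ is embedded in $\Sigma_{g,1}$ with $\alpha$ nonseparating. Then $\gamma_3\mathcal P$ maps into $\mathcal K_{g,1}$. Moreover, $[p,f]\in\gamma_3\mathcal P$ for all $p\in\mathcal P$ and $f\in\mathcal K(S)$.*

*Proof.* The group $\gamma_2\pi_1(S)$ is normally generated by simple separating loops (see the appendix of [16]). Suppose such a loop bounds $S'$. Up to inversion, it has a preimage in $\mathcal P$ of the form $T_{\alpha'}T_\alpha^{-1}T_{\partial S'}^{-1}$, where $\alpha$, $\alpha'$ and $\partial S'$ bound a pair of pants. This element lies in $\mathcal I_{g,1}$. By Johnson's formula for bounding pair maps [11], its image under $\tau$ lies in
$$W=[\alpha]\wedge\big(\wedge^2H_1(S;\mathbb Z)\big).$$

Let $Q$ be the normal closure in $\mathcal P$ of these preimages. Every element of $\mathcal P$ fixes $[\alpha]$ and changes classes in $H_1(S;\mathbb Z)$ by multiples of $[\alpha]$, so it fixes $W$ pointwise. The equivariance of $\tau$ now gives $\tau(Q)\subset W$ and $\tau([\mathcal P,Q])=0$. Since $Q$ surjects onto $\gamma_2\pi_1(S)$ and $T_\alpha$ is central, $[\mathcal P,Q]=\gamma_3\mathcal P$. This proves the first claim.

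The element $[p,f]\in\mathcal P$ projects into $\gamma_3\pi_1(S)$. It therefore equals $qT_\alpha^k$ for some $q\in\gamma_3\mathcal P$ and $k\in\mathbb Z$. Both $[p,f]$ and $q$ act trivially on $H_1(\Sigma_{g,1};\mathbb Z)$, so $k=0$. ∎

### 2.3. Pushing a handle

We now work on $\Sigma_{h,1}$ with $h\ge3$. Put $J=\{2,\dots,h\}$, and apply the construction of §2.2 with $S=\Sigma_J$ and $\alpha=\partial D_1$. Then $Y$ is the complement of the interior of $D_1$.

The group $\mathcal P$ fixes $D_1$ pointwise and acts trivially on homology. For $I\subset J$, the preimage of $\pi_I$ in $\mathcal P$ lies in $\mathrm{Mod}_{I\cup\{1\}}$. Let $\mathcal P_0$ be the preimage of $\gamma_2\pi_J$. It is generated by $[\mathcal P,\mathcal P]$ and the separating twist $T_\alpha$, so $\mathcal P_0\subset\mathcal K_{h,1}$.

We have $\pi_1(Y)=\langle c_1\rangle*\pi_J$. Let $R$ be the normal closure of $c_1$ in this group. Pushing $D_1$ along a loop conjugates $A_1$ by that loop, up to an error that lies in $R$.

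**Lemma 2.4.** *For every $u\in\gamma_2\pi_J$ there are $p\in\mathcal P_0$ and $r\in R$ such that $p(w)=(ru)w(ru)^{-1}$ for all $w\in A_1$. If $u\in\gamma_3\pi_J$, then $r$ can be chosen in $\gamma_3\pi$.*

*Proof.* Each $p\in\mathcal P$ takes $\eta_1$ to a path $e(p)\eta_1$ with $e(p)\in\pi_1(Y)$, and it conjugates $A_1$ by $e(p)$. Up to inversion, the image of $e(p)$ in $\pi_1(Y)/R=\pi_J$ is the loop along which $p$ pushes. This proves the first claim.

Every element of $R$ is congruent modulo $\gamma_3\pi$ to a power of $c_1$. Also $e(pT_\alpha^k)=e(p)c_1^{\pm k}$. A suitable choice of $k$ proves the second claim. ∎

The next lemma lets us control the error.

**Lemma 2.5.** *The group $R$ has a generating set whose elements have the form*
$$q\big(s\,c_h\,m(t)^{-1}\big),\qquad q,m\in\mathcal P_0,\quad s\in(\gamma_3\pi_{\{1,\dots,h-1\}})\,c_1,\quad t\in(\gamma_3\pi_{\{1,h\}})\,c_h .$$

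*Proof.* We first show that the $\mathcal P$-orbit of $c_1$ generates $R$. For a path $\xi$ in $Y$ with the same endpoints as $\eta_1$, write $c(\xi)=\xi\alpha\xi^{-1}$. These loops generate $R$. Take $\xi$ to be immersed, and induct on its number of double points.

If $\xi$ is embedded, then $\xi=f(\eta_1)$ for some $f\in\mathrm{Mod}(Y)=\mathcal P\rtimes\mathrm{Mod}_J$. Since $\mathrm{Mod}_J$ fixes $c_1$, the loop $c(\xi)$ lies in the $\mathcal P$-orbit of $c_1$.

Otherwise write $\xi=\xi_1\xi_2\xi_3$, where $\xi_3$ is the segment after the last crossing and $\xi_2$ is the loop based at that crossing. The path $\xi''=\xi_1\xi_3$ has fewer double points than $\xi$. So does the path $\xi'$ obtained by sliding the other strand at that crossing along $\xi_3$ and across $\alpha$. We have $\xi'\simeq c(\xi'')^{\pm1}\xi$. Thus $c(\xi)$ is a conjugate of $c(\xi')$ by $c(\xi'')^{\pm1}$, which completes the induction.

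Now take $p\in\mathcal P$. The quotient $\mathcal P/\mathcal P_0$ is $H_1(\Sigma_J;\mathbb Z)$, so we can write $p=qp'p''$ with
$$q\in\mathcal P_0,\qquad p'\in\mathcal P\cap\mathrm{Mod}_{\{1,\dots,h-1\}},\qquad p''\in\mathcal P\cap\mathrm{Mod}_{\{1,h\}}.$$
Set $s=p'(c_1)$, $t=p''(c_h)$ and $m=[p',p'']\in\mathcal P_0$. The Torelli group acts trivially on $\gamma_2\pi/\gamma_3\pi$, so $s$ and $t$ lie in the stated cosets.

Since $p'$ fixes $c_h$, we have $p'p''(c_h)=mp''p'(c_h)=m(t)$. Since $p''$ fixes $c_1c_h$, we have $p'p''(c_1c_h)=sc_h$. Therefore $p'p''(c_1)=s\,c_h\,m(t)^{-1}$, and $p(c_1)$ has the required form. ∎

## 3. Generating the commutator subgroup of a surface group

This section proves the first of our two generation statements.

**Lemma 3.1.** *Let $\pi=\pi_1(\Sigma_{4,1})$, and let $\mathcal M$ be generated by the $\mathcal K_I$ with $|I|=3$. Then $\gamma_2\pi$ is generated by the $\mathcal M$-orbits of the subgroups $\gamma_2\pi_I$ with $|I|=3$.*

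We begin with a statement in genus $3$.

**Lemma 3.2.** *Let $\pi=\pi_1(\Sigma_{3,1})$. Let $G$ be a $\mathcal K_{3,1}$-invariant subgroup of $\pi$ that contains $\gamma_2\pi_I$ whenever $|I|=2$. Assume that $f(w)w^{-1}\in G$ for all $f\in\mathcal K_{3,1}$ and $w\in A_1$. Then $w(\gamma_2\pi_{23})w^{-1}\subset G$ for all $w\in A_1$.*

*Proof.* Define
$$X=\{u\in\pi : wuw^{-1}\in G\text{ for all }w\in A_1\}.$$
This is a subgroup of $G$ containing $\gamma_2\pi_{12}$ and $\gamma_2\pi_{13}$. For $f\in\mathcal K_{3,1}$ and $w\in A_1$, put $\lambda=f(w)w^{-1}\in G$. Then
$$w f(u)w^{-1}=\lambda^{-1}f(wuw^{-1})\lambda ,\tag{2}$$
so $X$ is $\mathcal K_{3,1}$-invariant. Lemma 2.5 now shows that $R\subset X$.

Let $u\in\gamma_2\pi_{23}$. Choose $p$ and $r$ as in Lemma 2.4, and put $e=ru\in G$. For every $w\in A_1$,
$$we^{-1}w^{-1}=e^{-1}\cdot p(w)w^{-1}.\tag{3}$$
The right side lies in $G$. Hence $e\in X$, and so $u=r^{-1}e\in X$. ∎

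Reflecting the surface shows that Lemma 3.2 also holds with the indices $1$ and $3$ exchanged.

*Proof of Lemma 3.1.* Let $\Lambda\subset\gamma_2\pi$ be the subgroup generated by the orbits in question. Fix $y\in A_4$ and put
$$G=\{u\in\gamma_2\pi_{123} : yuy^{-1}\in\Lambda\}.$$
We check that $G$ satisfies the hypotheses of Lemma 3.2. It is $\mathcal K_{123}$-invariant because $\mathcal K_{123}$ fixes $y$. It contains $\gamma_2\pi_{12}$, $\gamma_2\pi_{13}$ and $\gamma_2\pi_{23}$. Finally, take $f\in\mathcal K_{123}$ and $w\in A_1$, and put $\lambda=f(w)w^{-1}\in\gamma_2\pi_{123}$. Then
$$f([y,w])=[y,\lambda w]=(y\lambda y^{-1})\,[y,w]\,\lambda^{-1}.$$
The elements $[y,w]$, $f([y,w])$ and $\lambda$ lie in $\Lambda$, so $\lambda\in G$.

Lemma 3.2 now gives the first of the following inclusions, for arbitrary $y_i\in A_i$:
$$\begin{aligned}
y_4y_1(\gamma_2\pi_{23})(y_4y_1)^{-1}&\subset\Lambda,\\
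y_4y_3(\gamma_2\pi_{12})(y_4y_3)^{-1}&\subset\Lambda,\\
y_1y_2(\gamma_2\pi_{34})(y_1y_2)^{-1}&\subset\Lambda.
\end{aligned}\tag{4}$$
The second follows in the same way from the reflected form of Lemma 3.2. The third follows by running the argument on $\Sigma_{234}$ with $y\in A_1$.

Choose $y_i\in A_i$ for $1\le i\le4$. For $\{i,j,k,l\}=\{1,2,3,4\}$, consider the coset
$$C_l=\Lambda\,y_iy_jy_ky_l .$$
Since $\gamma_2\pi_{ijk}\subset\Lambda$, this coset does not depend on the order of the first three factors. It also depends on those factors only through their homology classes.

By (4), we have $C_1=C_2=C_3=C_4$. The common coset therefore depends only on the class $v=[y_1]+\dots+[y_4]$. Call it $C(v)$.

For $z\in A_l$, the description of $C(v)$ as $C_l$ gives $C(v)z=C(v+[z])$. Since $C(0)=\Lambda$, it follows that $\Lambda x=C([x])$ for every $x\in\pi$. In particular, $\Lambda x=\Lambda$ for every $x\in\gamma_2\pi$. ∎

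## 4. Generating the third term of the lower central series

We now use Lemma 3.1 to go one step further down the series.

**Lemma 4.1.** *Let $\pi=\pi_1(\Sigma_{5,1})$, and let $\mathcal M$ be generated by the $\mathcal K_I$ with $|I|\le4$. Then $\gamma_3\pi$ is generated by the $\mathcal M$-orbits of the subgroups $\gamma_3\pi_I$ with $|I|\le4$.*

*Proof.* Let $\Lambda\subset\gamma_3\pi$ be the subgroup generated by these orbits. It contains every triple commutator of elements of $A_1\cup\dots\cup A_5$, and these normally generate $\gamma_3\pi$. It is therefore enough to show that each $A_l$ normalizes $\Lambda$.

By Lemma 2.1, the group $\mathcal M$ contains $\mathcal K(S)$ for every standard subsurface $S$ of genus at most $4$. If $S$ is also based, then $\Lambda$ contains $\gamma_3\pi_1(S)$. Hence every mapping class that permutes the handles normalizes $\mathcal M$ and preserves $\Lambda$. Some such mapping class takes $D_l\cup\eta_l$ to $D_1\cup\eta_1$, so we need only treat $l=1$.

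Define
$$X=\{u\in\pi : wuw^{-1}\in\Lambda\text{ for all }w\in A_1\}.$$
This is a subgroup of $\Lambda$ normalized by $A_1$, and we must show that $X=\Lambda$. Lemma 2.2 gives $f(w)w^{-1}\in\Lambda$ for $f\in\mathcal M$ and $w\in A_1$. By (2), the group $X$ is $\mathcal M$-invariant. It contains $\gamma_3\pi_I$ whenever $|I\cup\{1\}|\le4$. What remains is to prove that
$$\gamma_3\pi_{2345}\subset X .$$

Let $\mathcal P_0$ and $R$ be as in §2.3. Let $\mathcal M'\subset\mathcal M$ be generated by the $\mathcal K_I$ with $|I\cup\{1\}|\le4$. We proceed in three steps.

**Step 1.** *We have $\mathcal P_0\subset\mathcal M'$.*

Apply Lemma 3.1 to $\Sigma_{2345}$. It shows that $\gamma_2\pi_{2345}$ is generated by elements $f(u)$, where $f\in\mathcal M'\cap\mathrm{Mod}_{2345}$ and $u\in\gamma_2\pi_I$ for a three-element set $I\subset\{2,3,4,5\}$.

A preimage $\tilde u\in\mathcal P_0$ of $u$ lies in $\mathcal K_{I\cup\{1\}}\subset\mathcal M'$. Then $f\tilde uf^{-1}\in\mathcal M'$ is a preimage of $f(u)$. These preimages, together with $T_{\partial D_1}\in\mathcal M'$, generate $\mathcal P_0$.

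**Step 2.** *We have $R\cap\gamma_3\pi\subset X$.*

Apply Lemma 2.2 to the group $\mathcal M'$ with $L=X$. Together with Step 1, it gives
$$f(c_j)\in Xc_j\qquad\text{for all } f\in\mathcal P_0\text{ and all } j.\tag{5}$$
Consider a generator $q(s\,c_5\,m(t)^{-1})$ of $R$ from Lemma 2.5. Since $X$ contains $\gamma_3\pi_{1234}$ and $\gamma_3\pi_{15}$, we have $s\in Xc_1$ and $t\in Xc_5$. By (5), $m(t)\in Xc_5$, so $c_5m(t)^{-1}\in X$.

As $c_1$ normalizes $X$, we obtain $s\,c_5\,m(t)^{-1}\in Xc_1$. By (5) again, the image of this element under $q$ lies in $Xc_1$. Hence $R\subset X\langle c_1\rangle$. The step follows because $X\subset\gamma_3\pi$ and no nontrivial power of $c_1$ lies in $\gamma_3\pi$.

**Step 3.** *We have $\gamma_3\pi_{2345}\subset X$.*

Let $u\in\gamma_3\pi_{2345}$. Choose $p\in\mathcal P_0$ and $r\in R\cap\gamma_3\pi$ as in Lemma 2.4, and put $e=ru$. Step 2 gives $r\in X$. Since $u\in\Lambda$, we have $e\in\Lambda$.

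By Step 1 and Lemma 2.2, $p(w)w^{-1}\in\Lambda$ for every $w\in A_1$. Equation (3) then shows that $e\in X$. Hence $u=r^{-1}e\in X$. ∎

## 5. Proof of main theorem

We use the following generators of $\mathrm{Mod}_{g,1}$. Choose a nonseparating curve $\alpha_i$ in each handle $D_i$. For $1\le i<g$, join $\alpha_i$ to $\alpha_{i+1}$ by an arc $\epsilon_i$ that crosses $\Delta$ along the horizontal segment between the two handles. Let $\delta_i$ be the band sum of $\alpha_i$ and $\alpha_{i+1}$ along $\epsilon_i$.

The twists $T_{\delta_i}$ and the groups $\mathrm{Mod}_{\{i\}}$ generate $\mathrm{Mod}_{g,1}$, since for suitable choices they include the Humphries generators (see [10] and [9, §4.4]).

*Proof of Theorem B.* Let $\Gamma$ be the subgroup generated by the $\mathcal K_I$ with $|I|=5$. By Lemma 2.1, it contains $\mathcal B$, and it contains $\mathcal K(S)$ for every standard subsurface $S$ of genus at most $5$.

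Every separating twist is conjugate in $\mathrm{Mod}_{g,1}$ to an element of $\mathcal B$. Since separating twists generate $\mathcal K_{g,1}$, it suffices to prove that $\Gamma$ is normal in $\mathrm{Mod}_{g,1}$.

Each $\mathrm{Mod}_{\{i\}}$ normalizes each $\mathcal K_I$. So fix $I$ with $|I|=5$, and let $T=T_{\delta_i}^{\pm1}$. We must show that $T\mathcal K_IT^{-1}\subset\Gamma$. There are two cases.

**Case 1.** *The set $I$ contains both or neither of $i$ and $i+1$.*

Then $\delta_i$ can be isotoped into $\Sigma_I$ or off it. Either way, $T$ normalizes $\mathcal K_I$.

**Case 2.** *We have $\{i,i+1\}=\{j,l\}$ with $j\in I$ and $l\notin I$.*

Follow $\epsilon_i$ from $\alpha_l$ until it reaches $\partial\Sigma_I$. Use this arc as a band joining $S=\Sigma_I$ to a collar of $\alpha_l$. This produces a surface $Y$ as in §2.2, with $\alpha=\alpha_l$ and with disc-pushing group $\mathcal P$.

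The curve $\delta_i$ lies in $Y$, and it becomes isotopic to $\alpha_j$ when $\alpha_l$ is capped. Hence $T=pT_{\alpha_j}^{\pm1}$ for some $p\in\mathcal P$. The twist $T_{\alpha_j}$ normalizes $\mathcal K_I$, so Lemma 2.3 gives
$$T\mathcal K_IT^{-1}=p\,\mathcal K_I\,p^{-1}\subset(\gamma_3\mathcal P)\,\mathcal K_I .$$
It remains to see that $\gamma_3\mathcal P\subset\Gamma$.

Identify $S$ with $\Sigma_{5,1}$ so that handles go to handles and the foot of the band goes to the basepoint. By Lemma 4.1, the group $\gamma_3\mathcal P\cong\gamma_3\pi_1(S)$ is generated by $\mathcal K_I$-conjugates of elements that push $\alpha_l$ along loops in based standard subsurfaces $S'\subset S$ of genus at most $4$.

Each of these elements lies in $\mathcal K_{g,1}$ by Lemma 2.3. It is supported on a regular neighborhood of the union of $S'$, the band and $D_l$. That neighborhood is a standard subsurface of genus at most $5$, so the element lies in $\Gamma$. Since $\mathcal K_I\subset\Gamma$, we conclude that $\gamma_3\mathcal P\subset\Gamma$. ∎

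*Proof of Corollary C.* Put $V_g=H_1(\mathcal K_{g,1};\mathbb Z)$ for $g\ge5$, and $V_g=0$ for $g<5$. The braid group maps to $\mathrm{Mod}_{g,1}$ by permuting the handles. Pure braids land in $\mathcal B\subset\mathcal K_{g,1}$, so conjugation defines an action of the symmetric group on $V_g$.

The maps $V_g\to V_{g'}$ given by adding handles are equivariant, and permutations of the added handles fix their images. The $V_g$ therefore form an FI-module in the sense of [1]. By Theorem B and Lemma 2.1, this module is generated by the finitely generated abelian group $V_5$.

Church, Ellenberg, Farb and Nagpal [2] proved two facts that we now apply. First, submodules of finitely generated FI-modules over $\mathbb Z$ are finitely generated. The torsion subgroups of the $V_g$ form such a submodule, so they have a common exponent.

Second, the dimensions of a finitely generated FI-module over a field are eventually polynomial. This applies to $V_g\otimes\mathbb F=H_1(\mathcal K_{g,1};\mathbb F)$. The polynomial has degree at most $5$ by Theorem A, and degree at least $5$ by (1). ∎
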